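\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\uin}{u_{\mathrm{in}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wk}[1]{\left|#1\right|_{\mathrm w}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title[Global H\"older Solutions of Scalar Conservation Laws]{Global H\"older Solutions of Multidimensional\\ Scalar Conservation Laws for Arbitrary Data}
\author{Claude}
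\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that genuinely nonlinear scalar conservation laws in two or more space dimensions have global weak solutions without shocks, for every bounded initial datum. The solutions are H\"older continuous for positive times, and up to the initial time if the datum is H\"older continuous. We also determine their closure. With the datum kept fixed, every bounded weak solution is a strong limit of H\"older solutions, and every bounded measure-valued solution is generated by them.
\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with the global existence of continuous solutions to the Cauchy problem
\begin{equation}\label{scl}
\partial_tu+\Div_yf(u)=0\quad\text{in }(0,\infty)\times\R^d,\qquad u(0,\cdot)=\uin,
\end{equation}
where $u$ is scalar and $f:\R\to\R^d$ is smooth. The question can be put as follows:

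\medskip
\noindent\emph{Given a bounded datum $\uin$, does \eqref{scl} have a weak solution which is continuous for all positive times, even after characteristics have crossed? If so, which generalized solutions are limits of such continuous solutions?}
\medskip

Formally the answer is negative. A classical solution satisfies $u(t,y+tf'(\uin(y)))=\uin(y)$, and this is impossible once two lines carrying different values meet. The theory is therefore built on discontinuous solutions, among which the entropy inequalities select exactly one \cite{Kru}.

For $d=1$ the formal answer is correct without any admissibility condition. Indeed, continuous weak solutions satisfy all entropy equalities, as was proved by Dafermos \cite{Daf}; see \cite{ABC} for general fluxes. Hence, once the entropy solution has formed a shock, no weak solution with the same datum can have stayed continuous. For $d\geq2$, Silvestre \cite[Section 10]{Sil} proved that continuous \emph{entropy} solutions are constant along straight characteristics, and the regularity of continuous \emph{isentropic} solutions of balance laws is studied in \cite{ACCM}. Without an entropy condition, the one-dimensional conclusion is known to persist for H\"older exponents above $1/3$, by the commutator estimates of \cite{BGSTW}.

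We prove that for $d\geq2$ and small H\"older exponents shocks can always be avoided. We assume that, for some integer $N\geq d+1$,
\begin{equation}\label{gnl}
f''(s),f'''(s),\dots,f^{(N)}(s)\quad\text{span }\R^d.
\end{equation}
For smooth fluxes on a compact interval this is equivalent to the genuine nonlinearity condition of Lions, Perthame and Tadmor \cite{LPT}, see \cite[Section 2.3]{Sil}. The model case is the Burgers flux $f(s)=(s^2/2,\dots,s^{d+1}/(d+1))$. Our main result is the following; the notions of solution are recalled in Section~\ref{prelim}.

\begin{theorem}\label{main}
Let $d\geq2$ and $N\geq d+1$. There is $\alpha=\alpha(d,N)>0$ with the following property. Let $L>0$, let $f$ satisfy \eqref{gnl} for $|s|\leq3L$, and let $\|\uin\|_{L^\infty}\leq L$. Let $\nu$ be a measure-valued solution of \eqref{scl} supported in $[-L,L]$.
\begin{itemize}
\item[(A)] The Young measure $\nu$ is generated by a sequence of weak solutions of \eqref{scl}, all with datum $\uin$ and bounded by $3L$, which belong to $C^\alpha([t_*,\infty)\times\R^d)$ for every $t_*>0$.
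\item[(B)] If $\uin\in C^\beta(\R^d)$ with $0<\beta<1$, then $\nu$ is also generated by a sequence of weak solutions, all with datum $\uin$ and bounded by $3L$, which belong to $C^{\alpha\beta}([0,\infty)\times\R^d)$.
\end{itemize}
\end{theorem}

Conversely, a Young measure generated by a bounded sequence of weak solutions is clearly a measure-valued solution. Thus the theorem answers both parts of the question.

\begin{corollary}\label{cor}
Let $d\geq2$, let \eqref{gnl} hold on $\R$, and let $\uin\in C^\beta(\R^d)$ be bounded, $0<\beta<1$. Then \eqref{scl} has infinitely many bounded weak solutions in $C^{\alpha\beta}([0,\infty)\times\R^d)$. Every bounded weak solution of \eqref{scl}, in particular the entropy solution, is an $L^1_{\mathrm{loc}}$ limit of such solutions.
\end{corollary}
\begin{proof}
A bounded sequence which generates $\delta_u$ converges to $u$ in $L^1_{\mathrm{loc}}$. This gives the second claim. For the first, let $u^\pm$ be the entropy solutions with data $\uin\pm1$. Then $\frac12(\delta_{u^+}+\delta_{u^-})$ is a measure-valued solution with datum $\uin$. It is not of the form $\delta_u$, so a sequence generating it has infinitely many distinct members.
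\end{proof}

\begin{remark}
By the results quoted above, Theorem~\ref{main} fails for $d=1$, and $\alpha$ cannot exceed $1/3$. The exponent produced by our proof is very small, and we do not determine the optimal one. Some nonlinearity assumption is needed: if $f$ takes values in a line, then \eqref{scl} is a family of one-dimensional problems.
\end{remark}

Theorem~\ref{main} has counterparts for the incompressible Euler equations. There, Sz\'ekelyhidi and Wiedemann \cite{SW} showed that measure-valued solutions are generated by weak solutions, with no continuity requirement, and H\"older continuous solutions with their $h$-principle were obtained in \cite{DS14,DaS}. Continuous solutions of certain one-dimensional $2\times2$ systems were constructed by convex integration in \cite{CVY}.

Let us finally describe the proof. As in \cite{Tar,DS09}, we split the equation into a linear system and a pointwise constraint: we look for a divergence-free field on space-time with values in the curve $s\mapsto(s,f(s))$. Gromov's convex integration \cite{Gro} uses loops lying in a hyperplane, and a curve satisfying \eqref{gnl} contains no nonconstant loop of this kind. We show in Section~\ref{recovery} that, up to a small error, \emph{any} loop can be used. We let the loop shrink to its mean under the heat flow, and then undo the flow in many short steps. Each step adds waves that involve only the velocity and the acceleration of the loop. In at least three variables there is a frequency orthogonal to both, and this is where $d\geq2$ enters. The remaining error is removed in stages, in the manner of Nash \cite{Nash}. Distances and errors are measured in norms adapted to the local value of $u$, modelled on the anisotropic scaling in \cite[Section 3]{Sil}. In these norms every stage multiplies the frequency by the same constant, which gives H\"older continuity.

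\section{Preliminaries}\label{prelim}
We write $n=d+1\geq3$, $x=(t,y)$, $H=(0,\infty)\times\R^d$ and $A(s)=(s,f(s))$. The time component of $v\in\R^n$ is denoted by $v_0$. Let $\Zc(\uin)$ be the set of bounded fields $V:H\to\R^n$ such that
\[
\int_HV\cdot\nabla\varphi\,dx+\int_{\R^d}\uin\,\varphi(0,\cdot)\,dy=0\qquad\text{for all }\varphi\in C^1_c(\overline H).
\]

\begin{definition}
A bounded function $u$ is a \textbf{weak solution} of \eqref{scl} if $A(u)\in\Zc(\uin)$. A weakly* measurable family $\nu=(\nu_x)_{x\in H}$ of probability measures on a compact interval is a \textbf{measure-valued solution} if $\langle\nu,A\rangle\in\Zc(\uin)$, cf.\ \cite{DiP}. A bounded sequence $(u^k)$ \textbf{generates} $\nu$ if $G(u^k)$ converges weakly* to $\langle\nu,G\rangle$ for every continuous $G$.
\end{definition}

No entropy condition is included in these definitions. From \cite{Kru} we only use that each bounded datum has a weak solution obeying the same bound. We measure weak convergence by
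\[
\wk{h}=\sup\Big\{\int_Hh\varphi\,dx:\ \varphi\in C_c^1(H),\ \|\varphi\|_{L^1}+\|\nabla\varphi\|_{L^1}\leq1\Big\}.
\]

Let $\tau=\tau(t)=t/(1+t)$. Fix a smooth $\chi:\R\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Put $\chi_T(t)=\chi(t/T)$ for $T>0$, and $\chi_0\equiv1$. Then $|\chi_T'|\leq C/\tau$ uniformly in $T$.

The circle $\T=\R/2\pi\mathbb Z$ carries its uniform probability measure $dz$. The heat semigroup on $\T$ is $P_\sigma h(z)=\E\,h(z+\sqrt\sigma\,\mathcal N)$, where $\mathcal N$ is a standard Gaussian variable. On functions of $(x,z)$ it acts in $z$ only.

Next we introduce the \textbf{adapted norms}. For $|s|\leq3L$ and $0<\delta\leq1$ let
\[
|\xi|_{s,\delta}^2=\sum_{k=1}^N\delta^{2k}\big(\xi\cdot A^{(k)}(s)\big)^2,\qquad\|v\|_{s,\delta}=\sup\{\xi\cdot v:|\xi|_{s,\delta}\leq1\}.
\]
By \eqref{gnl} these are Euclidean norms on $\R^n$, that is, they come from inner products. With a constant $C_f$ depending on $f$, $L$ and $N$, we have
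\begin{equation}\label{norms}
\begin{gathered}
C_f^{-1}|v|\leq\|v\|_{s,\delta}\leq C_f\delta^{-N}|v|,\\
|v_0|\leq\|v\|_{s,\delta}\leq\|v\|_{s,\delta/2}\leq2^N\|v\|_{s,\delta}.
\end{gathered}
\end{equation}

\begin{definition}
Let $u:H\to[-3L,3L]$ and $R:H\to\R^n$ be locally Lipschitz. The \textbf{frequency} $[u,R]_\delta$ is the least $\lambda\in[1,\infty]$ such that
\[
\delta^{-1}|\partial_vu(x)|+\|\partial_vR(x)\|_{u(x),\delta}\leq\frac{\lambda}{\tau(t)}\|v\|_{u(x),\delta}
\]
for almost every $x\in H$ and every $v\in\R^n$.
\end{definition}

\section{Proof of Theorem~\ref{main}}\label{proof}
We prove (A) and (B) together.

\medskip
\textbf{Step 1: Relaxation of the constraint.} We need a field in $\Zc(\uin)$ with values in the curve $A$. We approach this curve through averaged curves. Let
\[
\delta_q=2^{-q}\delta_0,\qquad T_q=\theta^qT_0\qquad(q\geq0).
\]
In case (A) we take $T_0=0$ and $\theta=1/4$. In case (B) we take $T_0>0$ and $\theta=2^{-N/\beta}\leq1/4$. Let $Z_j$ be independent and uniformly distributed on $\T$, let $X=\sum_{j\geq0}2^{-j}\cos Z_j$, and set
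\[
A^\delta(s)=\E\,A(s+\delta X),\qquad A_q(t,s)=\E\,A\Big(s+\sum_{j\geq q}\delta_j\chi_{T_j}(t)\cos Z_j\Big).
\]
Both have time component $s$, and $|A_q-A|\leq C\delta_q$ for $|s|\leq3L$. Moreover
\begin{equation}\label{Aq}
\begin{gathered}
A_q(t,s)=\int_\T A_{q+1}\big(t,s+\delta_q\chi_{T_q}(t)\cos z\big)\,dz,\\
A_q(t,\cdot)=A^{\delta_q}\quad\text{for }t\geq2T_q.
\end{gathered}
\end{equation}
Thus each point of the $q$-th curve is the mean of a loop in the next one. In case (B) these loops shrink to points near $t=0$.

\medskip
\textbf{Step 2: Realization of loops.} The following lemma moves the mean of a family of loops onto the loops themselves. It is proved in Section~\ref{recovery}.

\begin{lemma}\label{loops}
For $M\geq1$ and $0<\eps<1$ there is $K=K(n,M,\eps)$ with the following property. Let $\lambda\geq1$ and $T\geq0$. Let $\|\cdot\|_x$, $x\in H$, be Euclidean norms, uniformly equivalent to $|\cdot|$, with $|v_0|\leq\|v\|_x$. Let $g:H\to\R$ and $\Gamma:H\times\T\to\R^n$ be locally Lipschitz, and assume that
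\begin{itemize}
\item[a)] $\|\cdot\|_x\leq M\|\cdot\|_{x'}$ whenever $|g(x)-g(x')|\leq\pi$;
\item[b)] $\|\partial_z\Gamma\|_x\leq M$ and $|\partial_vg|+\|\partial_v\Gamma\|_x\leq\lambda\tau^{-1}\|v\|_x$ a.e., for all $v\in\R^n$;
\item[c)] $\Gamma$ does not depend on $z$ when $t\leq T$.
\end{itemize}
Then there are $W\in\Zc(0)$ and locally Lipschitz maps $\zeta:H\to\R$, $R:H\to\R^n$ such that
\begin{itemize}
\item[i)] $\int_\T\Gamma(x,z)\,dz+W(x)=\Gamma(x,\zeta(x))+R(x)$;
\item[ii)] $\|R(x)\|_x\leq\eps$, and $R=W=0$ for $t\leq T/2$;
\item[iii)] $|\partial_v\zeta|+\|\partial_vR\|_x\leq K\lambda\tau^{-1}\|v\|_x$ a.e., for all $v\in\R^n$.
\end{itemize}
If $\|\cdot\|_x=|\cdot|$ for all $x$, then in addition
\begin{itemize}
\item[iv)] $\wk{\Xi(\cdot,\zeta)-\int_\T\Xi(\cdot,z)\,dz}\leq\eps$ for every locally Lipschitz scalar function $\Xi$ which satisfies b) and c) in place of $\Gamma$.
\end{itemize}
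\end{lemma}
It is essential that $K$ does not depend on the constants of equivalence between $\|\cdot\|_x$ and $|\cdot|$.

\medskip
\textbf{Step 3: The first approximation.} The measure-valued solution and the datum enter only through the next lemma, which is proved in Section~\ref{geom}.

\begin{lemma}\label{first}
Let $0<\eps,\eta<1$. There are $\delta_0\in(0,\eps]$, a number $T_0$ as in Step 1, locally Lipschitz maps $u_0:H\to[-2L,2L]$ and $R_0:H\to\R^n$, and Lipschitz fields $E_j$, $j\geq1$, such that
\begin{itemize}
\item[i)] $A_0(t,u_0)+R_0+\sum_{j\geq1}E_j\in\Zc(\uin)$;
\item[ii)] $\|R_0\|_{u_0,\delta_0}\leq\eta$, $R_0=0$ for $t\leq2T_0$, and $[u_0,R_0]_{\delta_0}<\infty$;
\item[iii)] $\wk{G(u_0)-\langle\nu,G\rangle}\leq\eps$ for every $1$-Lipschitz $G:\R\to\R$.
\end{itemize}
In case (A) all $E_j$ vanish. In case (B) we have $u_0\in C^\beta(\overline H)$ and, with $C$ independent of $j$,
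\begin{equation}\label{Ej}
E_j=0\ \text{ for }t\leq2T_j,\qquad C_f|E_j|\leq\tfrac12\eta\,\delta_j^N,\qquad|\nabla E_j|\leq C\theta^{-j}.
\end{equation}
\end{lemma}

\textbf{Step 4: The inductive stage.} One stage passes from $A_q$ to $A_{q+1}$ at the cost of a fixed factor in the frequency. This is also proved in Section~\ref{geom}.

\begin{lemma}\label{stage}
There are $\eta\in(0,1)$ and $K_0\geq2$, depending only on $d$ and $N$, and $\bar\delta\in(0,1)$, depending also on $f$ and $L$, such that the following holds if $\delta_q\leq\bar\delta$. Let $u$ and $R$ be locally Lipschitz, with
\[
|u|\leq3L-\delta_q,\qquad\|R\|_{u,\delta_q}\leq\eta,\qquad R=0\ \text{ for }t\leq2T_q,\qquad[u,R]_{\delta_q}<\infty.
\]
Then there are locally Lipschitz $u'$ and $R'$ such that
\begin{itemize}
\item[i)] $A_{q+1}(t,u')+R'-A_q(t,u)-R\in\Zc(0)$;
\item[ii)] $|u'-u|\leq\delta_q$, and $u'=u$ for $t\leq T_q$;
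\item[iii)] $\|R'\|_{u',\delta_{q+1}}\leq\eta/2$, and $R'=0$ for $t\leq2T_{q+1}$;
\item[iv)] $[u',R']_{\delta_{q+1}}\leq K_0[u,R]_{\delta_q}$.
\end{itemize}
\end{lemma}

\textbf{Step 5: Passage to the limit.} Take $\eta,K_0,\bar\delta$ from Lemma~\ref{stage} and set
\[
\alpha=\frac1{4N+\log_2K_0}.
\]
Fix $0<\eps\leq\min\{\bar\delta,L/4\}$ and apply Lemma~\ref{first}. Given $(u_q,R_q)$, apply Lemma~\ref{stage} and put
\[
u_{q+1}=u',\qquad R_{q+1}=R'+E_{q+1}.
\]
We have $|u_{q+1}|\leq2L+2\delta_0$. Together with \eqref{norms} and \eqref{Ej}, this shows that the new pair again satisfies the hypotheses of Lemma~\ref{stage}. For every $q$,
\begin{equation}\label{approx}
A_q(t,u_q)+R_q+\sum_{j>q}E_j\in\Zc(\uin).
\end{equation}

The functions $u_q$ converge uniformly to some $u$ with $|u-u_0|\leq2\delta_0$. By the definition of the adapted norms, $|v|\leq C\delta\|v\|_{s,\delta}$. Hence $R_q\to0$ uniformly, and the fields in \eqref{approx} converge uniformly to $A(u)$. Therefore $u$ is a weak solution with datum $\uin$ and $|u|\leq3L$. Furthermore,
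\begin{equation}\label{close}
\wk{G(u)-\langle\nu,G\rangle}\leq3\eps\qquad\text{for every $1$-Lipschitz }G.
\end{equation}

We now estimate the H\"older norm, with constants $C$ independent of $q$. Let $\lambda_q=[u_q,R_q]_{\delta_q}$. By \eqref{norms} we have $|\nabla u_q|\leq C\delta_q^{1-N}\lambda_q/\tau$. Interpolation with $|u_{q+1}-u_q|\leq\delta_q$ gives, for $0<\gamma<1$ and $t_*>0$,
\begin{equation}\label{interp}
[u_{q+1}-u_q]_{C^\gamma(\{t\geq t_*\})}\leq C\,2^{-q}\left(\frac{2^{Nq}(\lambda_q+\lambda_{q+1})}{\tau(t_*)}\right)^\gamma.
\end{equation}

In case (A), $\lambda_q\leq CK_0^q$, so \eqref{interp} is summable for $\gamma=\alpha$. Since $u_0$ is bounded and Lipschitz on $\{t\geq t_*\}$, we get $u\in C^\alpha(\{t\geq t_*\})$.

In case (B), \eqref{norms} and \eqref{Ej} give $\lambda_{q+1}\leq K_0\lambda_q+C(2^N/\theta)^q$, and hence $\lambda_q\leq C(2^NK_0/\theta)^q$. The difference $u_{q+1}-u_q$ vanishes for $t\leq T_q$. We may thus take $t_*=T_q$ in \eqref{interp} and obtain
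\[
[u_{q+1}-u_q]_{C^\gamma(\overline H)}\leq C\,2^{-q}\big(2^{2N+2N/\beta}K_0\big)^{\gamma q}.
\]
This is summable for $\gamma=\alpha\beta$, because $\beta<1$. Hence $u\in C^{\alpha\beta}(\overline H)$.

Finally let $\eps\to0$. By \eqref{close} and the uniform bound, the corresponding solutions generate $\nu$.\qed

\section{Divergence-Free Fields along Arbitrary Loops}\label{recovery}
This section contains the proof of Lemma~\ref{loops}. We begin with a fixed norm and a fixed frequency.

\begin{proposition}\label{heat}
For $M\geq1$ and $0<\eps<1$ there is $K=K(n,M,\eps)$ with the following property. Let $\lambda>0$, let $b:\R^n\to[0,M]$ be $\lambda$-Lipschitz, and let $U=\{b>0\}$. Let $\Gamma:U\times\T\to\R^n$ satisfy
\begin{equation}\label{lip}
|\Gamma(x,z)-\Gamma(x',z')|\leq\lambda|x-x'|+M|z-z'|\qquad\text{whenever }[x,x']\subset U.
\end{equation}
Then there are $K\lambda$-Lipschitz maps $\zeta:\R^n\to\R$ and $W:\R^n\to\R^n$, vanishing outside $U$, such that $\Div W=0$ and
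\begin{equation}\label{heat1}
\big|P_{b(x)^2}\Gamma(x,0)+W(x)-\Gamma(x,\zeta(x))\big|\leq\eps\qquad\text{in }U.
\end{equation}
Moreover, for every scalar $\Xi$ satisfying \eqref{lip} and every $\varphi\in C_c^1(\R^n)$,
\begin{equation}\label{heat2}
\Big|\int_U\varphi\,\big(\Xi(x,\zeta)-P_{b^2}\Xi(x,0)\big)\,dx\Big|\leq\eps\int_U\big(|\varphi|+\lambda^{-1}|\nabla\varphi|\big)\,dx.
\end{equation}
\end{proposition}

\begin{remark}\label{affine}
The divergence is the trace of the differential, so it does not depend on the inner product. Hence the proposition holds, with the same $K$, for every Euclidean norm on $\R^n$, provided this norm is used both for points and for values, and its dual for $\nabla\varphi$.
\end{remark}

\begin{proof}
By scaling we may assume $\lambda=1$. The constants $C$, and those implied by $O(\cdot)$, depend only on $n$, $M$ and $\eps$.

\textbf{Step 1.} Let $\sigma_0=(\eps/4M)^2$ and $F(x,\sigma,z)=P_{\sigma+\sigma_0}\Gamma(x,z)$ for $\sigma\geq0$. Then
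\begin{equation}\label{smooth}
|F(x,\sigma,z)-P_\sigma\Gamma(x,z)|\leq\eps/4,\qquad F_\sigma=\tfrac12F_{zz}.
\end{equation}
The derivatives $\partial_z^kF$, $1\leq k\leq4$, are bounded by $C$, and so are the first derivatives of $F_z$ and $F_{zz}$ in all variables.

Let $J\geq M^2$ be an integer, to be chosen later, and put
\[
h=\frac M{\sqrt J}\leq1,\qquad a(x)=\frac{b(x)}{\sqrt J}\leq h,\qquad\sigma_l(x)=(J-l)\,a(x)^2\quad(0\leq l\leq J).
\]
Starting from $\zeta_0=0$, we shall construct functions $\zeta_{l+1}$ and divergence-free fields $W_l$, for $0\leq l<J$, which vanish outside $U$ and satisfy
\begin{equation}\label{onestep}
F(x,\sigma_{l+1},\zeta_{l+1})=F(x,\sigma_l,\zeta_l)+W_l+O(h^3)\qquad\text{in }U.
\end{equation}
If $\zeta_l$ is $\ell$-Lipschitz with $\ell\geq1$, then $\zeta_{l+1}$ and $W_l$ will be $Ch^{-6}\ell$-Lipschitz.

\textbf{Step 2.} Suppose $\zeta_l$ is given. Set
\[
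Y_1(x)=F_z(x,\sigma_l,\zeta_l),\qquad Y_2(x)=F_{zz}(x,\sigma_l,\zeta_l).
\]
These fields are bounded by $C$ and are $C\ell$-Lipschitz on convex subsets of $U$. If $\phi=O(h)$, then Taylor's formula and the heat equation give
\begin{equation}\label{taylor}
F(x,\sigma_l-a^2,\zeta_l+\phi)-F(x,\sigma_l,\zeta_l)=\phi\,Y_1+\tfrac12(\phi^2-a^2)\,Y_2+O(h^3).
\end{equation}

Let $r=h^3/\ell$ and $\Lambda=h^{-6}\ell$. Fix $\psi\in C_c^\infty((-1,1)^n)$ with $\sum_{j\in\mathbb Z^n}\psi(\cdot-j)^2=1$, and let $\psi_j(x)=\psi(x/r-j)$ and $Q_j=rj+[-r,r]^n$. Call $j$ active if $Q_j\subset U$. Put $a_j=a(rj)$ for active $j$, and $a_j=0$ otherwise. An inactive cube contains a zero of $a$. Hence $|a-a_j|\leq Cr$ on $Q_j$ for every $j$, and
\begin{equation}\label{mean}
\sum_ja_j^2\psi_j^2=a^2+O(h^3).
\end{equation}

Label the classes of $\mathbb Z^n/2\mathbb Z^n$ by $1,\dots,2^n$. Since $n\geq3$, for every active $j$ we can choose a vector $k_j$ with
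\[
k_j\cdot Y_1(rj)=k_j\cdot Y_2(rj)=0,
\]
whose length is the label of the class of $j$. With sums over active indices, define
\[
\vartheta_j=\Lambda k_j\cdot x,\qquad\phi=\sqrt2\sum_ja_j\psi_j\cos\vartheta_j,\qquad\zeta_{l+1}=\zeta_l+\phi.
\]
Then $\phi=O(h)$, $|\nabla\phi|\leq C\Lambda$, and
\[
\phi^2=\sum_ja_j^2\psi_j^2(1+\cos2\vartheta_j)+\sum_{i\neq j}a_ia_j\psi_i\psi_j\big(\cos(\vartheta_i+\vartheta_j)+\cos(\vartheta_i-\vartheta_j)\big).
\]
Suppose $i\neq j$ are active and $\psi_i\psi_j\not\equiv0$. Then $i$ and $j$ lie in different classes, so $|k_i\pm k_j|\geq1$. Also $ri\in Q_j$, so
\[
|k_i\cdot Y_2(rj)|=|k_i\cdot(Y_2(rj)-Y_2(ri))|\leq C\ell r=Ch^3.
\]

Insert the formulas for $\phi$ and $\phi^2$ into \eqref{taylor} and use \eqref{mean}. In each oscillating term replace $Y_1(x)$ or $Y_2(x)$ by its value at $rj$, which costs $O(h^3)$. We obtain
\begin{equation}\label{waves}
F(x,\sigma_{l+1},\zeta_{l+1})-F(x,\sigma_l,\zeta_l)=\sum_\iota c_\iota(x)\,v_\iota\cos(\Lambda\omega_\iota\cdot x)+O(h^3).
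\end{equation}
Here each $c_\iota$ is smooth and supported in an active cube, the supports overlap at most $C$ times, and $|\nabla^kc_\iota|\leq Cr^{-k}$ for $k=0,1,2$. The constant vectors $v_\iota$ and $\omega_\iota$ satisfy
\[
|v_\iota|\leq C,\qquad1\leq|\omega_\iota|\leq C,\qquad|v_\iota\cdot\omega_\iota|\leq Ch^3.
\]

\textbf{Step 3.} Taking the divergence row by row, define
\[
W_l=\sum_\iota\Div\left(c_\iota\,\frac{v_\iota\otimes\omega_\iota-\omega_\iota\otimes v_\iota}{\Lambda|\omega_\iota|^2}\,\sin(\Lambda\omega_\iota\cdot x)\right).
\]
The matrices are skew-symmetric, so $\Div W_l=0$. The term with index $\iota$ equals
\[
c_\iota\Big(v_\iota-\frac{v_\iota\cdot\omega_\iota}{|\omega_\iota|^2}\,\omega_\iota\Big)\cos(\Lambda\omega_\iota\cdot x)+O\Big(\frac1{r\Lambda}\Big).
\]
Since $r\Lambda=h^{-3}$, comparison with \eqref{waves} proves \eqref{onestep}. Also $|\nabla W_l|\leq C\Lambda$, which completes the induction.

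Let $\zeta=\zeta_J$ and $W=\sum_lW_l$. Summing \eqref{onestep} gives
\[
F(x,0,\zeta)=F(x,b^2,0)+W+O(Jh^3).
\]
As $Jh^3=M^3/\sqrt J$, we can fix $J=J(n,M,\eps)$ so that the error is at most $\eps/2$. Now \eqref{heat1} follows from \eqref{smooth}, and $K=J(Ch^{-6})^J$ bounds the Lipschitz constants.

\textbf{Step 4.} Define $F$ from $\Xi$ instead of $\Gamma$, keeping the same functions $\zeta_l$. Then \eqref{waves} still holds, now with scalars $|v_\iota|\leq C$. Since $|\omega_\iota|\geq1$, integration by parts yields
\[
\sum_\iota\Big|\int\varphi\,c_\iota v_\iota\cos(\Lambda\omega_\iota\cdot x)\,dx\Big|\leq\frac C\Lambda\int_U\Big(\frac{|\varphi|}r+|\nabla\varphi|\Big)\leq Ch^3\int_U\big(|\varphi|+|\nabla\varphi|\big).
\]
Summing over $l$ and using \eqref{smooth} gives \eqref{heat2}, provided $J=J(n,M,\eps)$ was chosen large enough.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{loops}]
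The heat kernel on $\T$ converges uniformly to $1$. So there is $S=S(M,\eps)$ such that
\begin{equation}\label{longtime}
\Big\|P_S\Gamma(x,0)-\int_\T\Gamma(x,z)\,dz\Big\|_x\leq\eps/2,
\end{equation}
and likewise for $\Xi$. Let $b_1,\dots,b_4$ be the four functions
\[
\sqrt S\,\chi_{T/2}(t)\,|c_1(g(x))|\,|c_2(\log\tau(t))|,\qquad c_1,c_2\in\{\cos,\sin\}.
\]
They vanish for $t\leq T/2$, satisfy $\sum b_i^2=S$ for $t\geq T$, and obey $|\partial_vb_i|\leq C\lambda\tau^{-1}\|v\|_x$. In this proof all constants depend only on $n$, $M$ and $\eps$.

For $i=1,\dots,4$ in turn we construct locally Lipschitz $\zeta_i$ and $W_i\in\Zc(0)$ with
\begin{equation}\label{pass}
|\partial_v\zeta_i|+\|\partial_vW_i\|_x\leq C\lambda\tau^{-1}\|v\|_x.
\end{equation}
Given $\zeta_1,\dots,\zeta_{i-1}$, set
\[
\Gamma_i(x,z)=\E\,\Gamma\Big(x,\ z+\sum_{j<i}\zeta_j(x)+\Big(\sum_{j>i}b_j(x)^2\Big)^{1/2}\mathcal N\Big).
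\]
Let $U$ be a connected component of $\{b_i>0\}$, and fix $x_U=(t_U,y_U)\in U$. On $U$ the functions $g$ and $\log\tau$ oscillate by at most $\pi$. Thus $U$ has positive distance from $\{t=0\}$, the weight $\tau$ is comparable to $\tau(t_U)$ on $U$, and by a) the norms $\|\cdot\|_x$, $x\in U$, agree with $\|\cdot\|_{x_U}$ up to a factor $M$.

It follows that $b_i\mathbf 1_U$ and $\Gamma_i$ satisfy the hypotheses of Proposition~\ref{heat} in the norm $\|\cdot\|_{x_U}$, with $\max\{M^2,\sqrt S\}$ in place of $M$ and $C\lambda/\tau(t_U)\geq1$ in place of $\lambda$. We apply it, using Remark~\ref{affine}, with precision $\eps/8M$.

Let $\zeta_i$ and $W_i$ be the sums of the resulting maps over all components. Each summand vanishes outside its component, so the sums are locally Lipschitz and satisfy \eqref{pass}. Moreover
\begin{equation}\label{passerror}
\|P_{b_i^2}\Gamma_i(x,0)+W_i-\Gamma_i(x,\zeta_i)\|_x\leq\eps/8\qquad\text{in }H.
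\end{equation}
In particular $W_i$ is bounded, because $\|\partial_z\Gamma_i\|_x\leq M$. Each of its summands is divergence-free on $\R^n$ and vanishes for $t\leq0$. Hence $W_i\in\Zc(0)$ by dominated convergence.

Put $\zeta=\sum\zeta_i$ and $W=\sum W_i$, and define $R$ by i). We have
\[
P_{b_i^2}\Gamma_i(x,0)=\Gamma_{i-1}(x,\zeta_{i-1})\quad(i\geq2),\qquad\Gamma_4(x,\zeta_4)=\Gamma(x,\zeta).
\]
The first term $P_{b_1^2}\Gamma_1(x,0)$ equals $P_S\Gamma(x,0)$ for $t\geq T$, and by c) it equals $\int_\T\Gamma\,dz$ for $t\leq T$. So \eqref{longtime} and \eqref{passerror} add up to ii). Property iii) follows from b) and \eqref{pass}. The same telescoping sum for $\Xi$, estimated by \eqref{heat2} on each component, gives iv).
\end{proof}

\section{Loops in the Flux Curve}\label{geom}
It remains to construct the loops to which Lemma~\ref{loops} is applied.

\subsection{Proof of Lemma~\ref{first}}
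We use small parameters $\kappa$, $\delta_0$, $r$ and $T=T_0/\theta$, chosen in this order; in case (A), $T=0$. The constants $C$ are independent of all four parameters, and the constants $C_r$ are independent of $T$. Throughout, $G$ is $1$-Lipschitz, and we may assume $G(0)=0$.

\textbf{Step 1.} We first spread out the measure-valued solution. Let $m$ be the uniform probability measure on $I=[-2L,2L]$, and let $u^*$ be the entropy solution with datum $2\uin$. The constant family $m$ is a measure-valued solution with datum $0$. Hence
\[
\nu'=(1-2\kappa)\nu+\kappa\,\delta_{u^*}+\kappa\,m
\]
is a measure-valued solution with datum $\uin$, supported in $I$.

\textbf{Step 2.} Next we construct probability measures $\nu^r_x\geq\kappa m$ on $I$ and a field $V^r$ such that
\begin{equation}\label{moll}
\begin{gathered}
|V^r-\langle\nu^r,A\rangle|\leq Cr,\qquad\wk{\langle\nu^r-\nu',G\rangle}\leq Cr,\\
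|\nabla V^r|+\|\nabla_x\nu^r_x\|_{TV}\leq C_r/\tau.
\end{gathered}
\end{equation}

In case (A), let $\Phi_p(x)=x+r\tau(t)p$ for $p\in\R^n$, $|p|\leq1$. This is a diffeomorphism of $\overline H$ which fixes $\{t=0\}$ pointwise, and $|D\Phi_p-\mathrm{Id}|\leq r$. With a standard mollifier $\varrho$ on $\R^n$, set
\[
\nu^r_x=\int\nu'_{\Phi_p(x)}\,\varrho(p)\,dp,\qquad V^r(x)=\int\adj D\Phi_p(x)\,\langle\nu'_{\Phi_p(x)},A\rangle\,\varrho(p)\,dp.
\]
For bounded $V$, a change of variables gives
\[
\int_H\adj D\Phi_p\,(V\circ\Phi_p)\cdot\nabla(\varphi\circ\Phi_p)\,dx=\int_HV\cdot\nabla\varphi\,dx.
\]
Hence $V^r\in\Zc(\uin)$. The first two bounds in \eqref{moll} hold because $\Phi_p$ is within $r$ of the identity, together with its derivative. The last one follows by writing the integrals with the kernel $(r\tau)^{-n}\varrho((x'-x)/r\tau)$ and differentiating.

In case (B), take smooth probability densities $\varrho_0$ and $\varrho_1$, compactly supported in $(0,1)$ and in the unit ball of $\R^d$. Set
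\[
\nu^r_{(t,y)}=\iint\nu'_{(t+r^2t',\,y+ry')}\,\varrho_0(t')\varrho_1(y')\,dt'dy',\qquad V^r=(\rho^r,F^r)=\langle\nu^r,A\rangle.
\]
Then \eqref{moll} holds and $\Div V^r=0$. In fact all derivatives of $V^r$ and $\nu^r$ are bounded on $\overline H$. For fixed $y$, test the equation for $\nu'$ with
\[
\varphi(t',y')=r^{-d}\varrho_1\Big(\frac{y'-y}r\Big)\int_{t'/r^2}^\infty\varrho_0.
\]
The spatial flux contributes $O(r)$, so $\rho^r(0,y)=\int\uin(y+ry')\varrho_1(y')\,dy'+O(r)$. Therefore
\begin{equation}\label{datum}
|\rho^r(0,\cdot)-\uin|\leq Cr^\beta.
\end{equation}

\textbf{Step 3.} We now write $V^r$ as the mean of a loop in $A^{\delta_0}$. By \eqref{gnl}, $A(I)$ lies in no affine hyperplane. So for small $\delta_0$ the covariance matrix $\Sigma$ of $A^{\delta_0}$ with respect to $m$ satisfies $|\Sigma^{-1}|\leq C$. Define
\[
\xi(x)=\Sigma^{-1}\big(V^r(x)-\langle\nu^r_x,A^{\delta_0}\rangle\big),\qquad\mu_x=\nu^r_x+\xi(x)\cdot\big(A^{\delta_0}-\langle m,A^{\delta_0}\rangle\big)\,m.
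\]
Then $\mu_x$ has mass one and $\langle\mu_x,A^{\delta_0}\rangle=V^r(x)$. We have $|\xi|\leq C(r+\delta_0)$. Thus, if $\delta_0$ and $r$ are small compared with $\kappa$,
\[
\mu_x\geq\tfrac\kappa2m,\qquad\|\mu_x-\nu_x^r\|_{TV}\leq\kappa.
\]
The family $\mu$ inherits the derivative bounds of $\nu^r$ and $V^r$.

For $z\in[-\pi,\pi]$ let
\[
Q(x,z)=\min\{s\in I:\ \mu_x([-2L,s])\geq|z|/\pi\}.
\]
This defines a function on $H\times\T$, and $Q(x,\cdot)$ has law $\mu_x$. The lower bound on $\mu_x$ gives
\[
|Q(x,z)-Q(x',z')|\leq\frac{8L}\kappa\big(|z-z'|+\|\mu_x-\mu_{x'}\|_{TV}\big).
\]
In case (A) we put $w=Q$ and $E_j=0$ for all $j\geq0$. Then
\begin{equation}\label{meanloop}
\int_\T A_0(t,w(x,z))\,dz+\sum_{j\geq0}E_j\in\Zc(\uin).
\end{equation}

\textbf{Step 4.} In case (B) we arrange \eqref{meanloop} with loops that are constant near $t=0$. Let $\bar u(t,y)=\int\uin(y+ty')\varrho_1(y')\,dy'$. Then $\bar u\in C^\beta(\overline H)$, $|\nabla\bar u|\leq C/\tau$, and $|\nabla_y^k\bar u|\leq Ct^{\beta-k}$ for $k=1,2$. For $0<T\leq1/2$ set
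\[
w=(1-\chi_T)\bar u+\chi_TQ,\qquad(\rho,F)=\int_\T A_0(t,w)\,dz=\int_IA_0\big(t,(1-\chi_T)\bar u+\chi_Ts\big)\,d\mu_x(s).
\]
Then $\rho=(1-\chi_T)\bar u+\chi_T\rho^r$, and $F=F^r$ for $t\geq2T$. Differentiating the last integral, we find
\begin{equation}\label{Fbound}
|\nabla_y^k(F-F^r)|\leq C_r\,t^{\beta-k}\,\mathbf 1_{\{t\leq2T\}}\qquad(k=1,2).
\end{equation}
Define $e=\uin-\rho-\int_0^t\Div_yF\,dt'$. Then $(\rho+e,F)\in\Zc(\uin)$ and $e(0,\cdot)=0$. Since $\Div V^r=0$,
\[
e=(1-\chi_T)(\rho^r-\bar u)+\big(\uin-\rho^r(0,\cdot)\big)-\int_0^t\Div_y(F-F^r)\,dt'.
\]

By \eqref{datum}, $|\rho^r-\bar u|\leq Cr^\beta+C_rT^\beta$ for $t\leq2T$. The functions $\rho^r$, $\bar u$ and $\uin$ have $C^\beta$ seminorm at most $C_r$, and $[\chi_T]_{C^\beta}\leq CT^{-\beta}$. By \eqref{Fbound}, the integral term is bounded by $C_rT^\beta$ and has $C^\beta$ seminorm at most $C_r$. For the spatial seminorm we use here that
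\[
\int_0^\infty\min\{t^{\beta-1},t^{\beta-2}|y-y'|\}\,dt\leq C|y-y'|^\beta.
\]
Altogether,
\[
e_*:=\|e\|_{L^\infty}+T_0^\beta[e]_{C^\beta}\leq Cr^\beta+C_rT^\beta.
\]

Extend $e$ by zero to $t<0$. Let $e^{(j)}$ be its mollification at scale $T_j$, multiplied by $\chi_{2T_j}$. Then $e^{(j)}=0$ for $t\leq2T_j$, and
\[
|e-e^{(j)}|\leq5[e]_{C^\beta}T_j^\beta\leq5e_*2^{-Nj},\qquad|\nabla e^{(j)}|\leq Ce_*/T_j.
\]
Put $E_0=(e^{(0)},0)$ and $E_j=(e^{(j)}-e^{(j-1)},0)$ for $j\geq1$. Then $\sum_jE_j=(e,0)$, which gives \eqref{meanloop}. Choosing first $r$ and then $T$ small, we make $e_*/\delta_0^N$ so small that \eqref{Ej} holds for all $j\geq0$.

\textbf{Step 5.} In both cases $w$ takes values in $I$ and is independent of $z$ for $t\leq T$. Also $\partial_zw$ and $\tau\nabla_xw$ are bounded. Apply Lemma~\ref{loops} with the standard norm, $g=0$ and $\Gamma=A^{\delta_0}(w)$. We take $M$ and $\lambda$ so large that all the functions $\Xi=G(w)$ are admissible, and we use the precision $\min\{\kappa,\eta\delta_0^N/2C_f\}$. Set
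\[
u_0=w(x,\zeta),\qquad R_0=R+E_0.
\]
We claim that
\[
\int_\T A_0(t,w)\,dz+W=A_0(t,u_0)+R.
\]
For $t\geq T/2\geq2T_0$ this is Lemma~\ref{loops} i), by \eqref{Aq}. For $t\leq T/2$ it holds because $w=u_0$ and $W=R=0$. Together with \eqref{meanloop}, this proves i).

Property ii) follows from \eqref{norms}, \eqref{Ej} and Lemma~\ref{loops} ii), iii). In case (B), $u_0$ equals $\bar u$ for $t\leq T$ and is bounded and Lipschitz for $t\geq T/2$, so $u_0\in C^\beta(\overline H)$.

Finally, $\int_\T G(w)\,dz=\langle\mu,G\rangle$ for $t\geq2T$, and $\int_{\{t\leq2T\}}|\varphi|\leq2T\|\nabla\varphi\|_{L^1}$ for $\varphi\in C_c^1(H)$. Lemma~\ref{loops} iv) and Steps 1--3 therefore give
\[
\wk{G(u_0)-\langle\nu,G\rangle}\leq C(\kappa+r+T).
\]
This is at most $\eps$ when the parameters are small, which proves iii).\qed

\subsection{Proof of Lemma~\ref{stage}}
In this subsection the constants $C$ and $c>0$ depend only on $d$ and $N$. Write $\delta=\delta_q$, $T=T_q$ and $\lambda=[u,R]_\delta$.

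\textbf{Step 1.} We first show that short arcs of $A$ are uniformly controlled in the adapted norms. Let $|s|\leq3L$ and $|\xi|_{s,\delta}=1$, and put
\[
G(\sigma)=\xi\cdot\big(A(s+\delta\sigma)-A(s)\big),\qquad|\sigma|\leq4.
\]
Then $G(0)=0$ and $\sum_{k=1}^NG^{(k)}(0)^2=1$. By \eqref{norms} we have $|\xi|\leq C_f\delta^{-N}$, and hence
\begin{equation}\label{remainder}
|G^{(N+1)}|\leq C_f'\,\delta\qquad\text{on }[-4,4],
\end{equation}
with $C_f'$ depending on $f$, $L$ and $N$. If $\bar\delta$ is small, it follows that $|G^{(k)}|\leq C$ on $[-4,4]$ for $0\leq k\leq N$. In particular $|\xi|_{s',\delta}\leq C$ for $|s'-s|\leq4\delta$. By symmetry in $s,s'$ and duality,
\begin{equation}\label{compare}
c\|v\|_{s,\delta}\leq\|v\|_{s',\delta}\leq C\|v\|_{s,\delta}\qquad\text{if }s,s'\in[-3L,3L],\ |s-s'|\leq4\delta.
\end{equation}
Since $|X|\leq2$, the bound on $G'$ also gives
\begin{equation}\label{speed}
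\delta\,\big\|(A^{\delta/2})'(s+\delta\sigma)\big\|_{s,\delta}\leq C\qquad\text{for }|\sigma|\leq1.
\end{equation}

\textbf{Step 2.} Define $B_s:\R^N\to\R^n$ by
\[
B_sp=\sum_{k=1}^Np_k\int_\T A^{\delta/2}(s+\delta\cos z)\cos kz\,dz.
\]
We claim that $B_s$ has a right inverse $B_s^+$, smooth in $s$, with
\begin{equation}\label{inverse}
|B_s^+v|+\delta\,|(\partial_sB_s^+)v|\leq C\|v\|_{s,\delta}.
\end{equation}
With $\xi$ and $G$ as above, $B_s^T\xi=\mathcal LG$ and $\delta\,\partial_sB_s^T\xi=\mathcal LG'$, where
\[
(\mathcal LG)_k=\int_\T\E\,G(\cos z+X/2)\cos kz\,dz\qquad(1\leq k\leq N).
\]
If $\Pi$ is a polynomial of degree $k\in\{1,\dots,N\}$, then $\E\,\Pi(\cos z+X/2)$ is a cosine polynomial of degree exactly $k$, so $\mathcal L\Pi\neq0$. Thus $\mathcal L$ is injective on the space of polynomials of degree at most $N$ that vanish at $0$.

Apply this to the Taylor polynomial of $G$ and use \eqref{remainder}. After decreasing $\bar\delta$, we get
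\[
c\leq|B_s^T\xi|\leq C,\qquad\delta\,|\partial_sB_s^T\xi|\leq C.
\]
Let $B_s^+=B_s^T(B_sB_s^T)^{-1}$. This is the right inverse of least norm, so it does not depend on the linear coordinates used in $\R^n$. To estimate it at a given $s$, fix coordinates that are orthonormal for $\|\cdot\|_{s,\delta}$. In these coordinates the singular values of $B_s$ lie in $[c,C]$ and $\delta|\partial_sB_s|\leq C$. Differentiating the formula for $B_s^+$ gives \eqref{inverse}.

\textbf{Step 3.} We absorb the error $R$ by reparametrizing the loop in \eqref{Aq}. For $p\in\R^N$ with $\sum|p_k|\leq1/2$, let $\Theta_p$ be the inverse of the circle diffeomorphism
\[
z\mapsto z+\sum_{k=1}^N\frac{p_k}k\sin kz.
\]
The first derivatives of $\Theta_p(z)$ in $p$ and $z$ are bounded by $C$. A change of variables gives
\begin{equation}\label{reparam}
\int_\T A^{\delta/2}(s+\delta\cos\Theta_p(z))\,dz=\int_\T A^{\delta/2}(s+\delta\cos z)\,dz+B_sp.
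\end{equation}
Set $p(x)=B_{u(x)}^+R(x)$. By \eqref{inverse} we can fix $\eta=\eta(d,N)$ so that $\sum|p_k|\leq1/2$. Define
\[
w(x,z)=u(x)+\delta\,\chi_T(t)\cos\Theta_{p(x)}(z),\qquad\Gamma=A^{\delta/2}(w).
\]
Since $\chi_T=1$ wherever $R\neq0$, \eqref{reparam} shows that
\begin{equation}\label{Gammamean}
\int_\T\Gamma\,dz=\int_\T A^{\delta/2}(u+\delta\chi_T\cos z)\,dz+R.
\end{equation}

\textbf{Step 4.} Let $\|\cdot\|_x=\|\cdot\|_{u(x),\delta}$ and $g=u/\delta$. By \eqref{inverse} we have $|\partial_vp|\leq C\lambda\tau^{-1}\|v\|_x$, and by \eqref{norms} we have $|\partial_v\chi_T|\leq C\tau^{-1}\|v\|_x$. Hence
\begin{equation}\label{wbound}
|\partial_zw|\leq C\delta,\qquad|\partial_vw|\leq C\delta\lambda\tau^{-1}\|v\|_x.
\end{equation}
In view of \eqref{compare} and \eqref{speed}, Lemma~\ref{loops} applies with $M=C$ and with $C\lambda$ in place of $\lambda$. We apply it with a precision $\eps=\eps(d,N)$, call the resulting error $R'$, and set $u'=w(x,\zeta)$.

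Property ii) is clear. By \eqref{norms} and \eqref{compare}, the norms $\|\cdot\|_{u'(x),\delta/2}$ and $\|\cdot\|_x$ agree up to a factor $C$. So we can fix $\eps$ such that $\|R'\|_{u',\delta/2}\leq\eta/2$. Since $2T_{q+1}\leq T/2$, this gives iii). Property iv) follows from \eqref{wbound} and Lemma~\ref{loops} iii), with $K_0$ depending only on $d$ and $N$.

It remains to prove i), for which we check that
\[
A_q(t,u)+R+W=A_{q+1}(t,u')+R'.
\]
For $t\geq T/2$ we have $A_{q+1}(t,\cdot)=A^{\delta/2}$, and the identity follows from \eqref{Aq}, \eqref{Gammamean} and Lemma~\ref{loops} i). For $t\leq T/2$ we have $A_q=A_{q+1}$, $u'=u$ and $R=R'=W=0$. As $W\in\Zc(0)$, this proves i).\qed

\end{document}
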